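\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\sG}{\mathsf G}

\title[Prescribing the Robin function]{Prescribing the Robin function\\ in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every smooth function on a closed Riemannian three-manifold is the Robin function, or equivalently the mass function, of exactly one coercive operator $-\Delta+a$ with smooth $a$. On convex and on smooth bounded domains in $\R^3$ we determine all smooth potentials for which the Sobolev inequality holds with its sharp constant. Through their Robin functions they correspond one-to-one to the nonnegative smooth functions on the domain. The zero function gives a M\"obius covariant Hardy weight that cannot be increased anywhere. This yields a form of the sharp Hardy--Sobolev--Maz'ya inequality for general three-dimensional domains, as asked for by Benguria, Frank and Loss.
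\end{abstract}

\maketitle

\section{Introduction and main results}

This paper is about the inequality
\begin{equation}\label{sob}
\int_\Omega\big(|\nabla u|^2+au^2\big)\ge S\Big(\int_\Omega u^6\Big)^{1/3}
\qquad\text{for all } u\in C_c^\infty(\Omega),
\end{equation}
where $\Omega\subset\R^3$ is a domain, $a$ is a locally bounded function and $S=3(\pi/2)^{4/3}$ is the Sobolev constant. No larger constant is possible, as one sees by concentrating $u$ at a point. Br\'ezis and Nirenberg \cite{BN} discovered that \eqref{sob} can hold for negative $a$, which does not happen in higher dimensions. Following Hebey and Vaugon \cite{HV}, a continuous $a$ is called \emph{critical} if \eqref{sob} holds for $a$, but fails for every continuous $\tilde a\le a$ with $\tilde a\not\equiv a$.

The object that governs \eqref{sob} is the Robin function. Let $G_a$ be the Dirichlet Green's function of $-\Delta+a$, normalized as in \cite{FKK2} by $(-\Delta+a)G_a(\cdot,y)=4\pi\delta_y$. If $\Omega$ or $a$ is unbounded, we mean the minimal Green's function; see Section \ref{sec:comp}. The Robin function and its zero set are
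$$
\phi_a(x):=\lim_{y\to x}\Big(\frac1{|x-y|}-G_a(x,y)\Big),
\qquad
\mathcal N_a:=\{x\in\Omega:\ \phi_a(x)=0\}.
$$
For smooth bounded $\Omega$ and bounded, sufficiently regular $a$, Br\'ezis \cite{Br} showed that \eqref{sob} implies $\phi_a\ge0$, and Druet \cite{Dr} proved the converse; see also \cite{Es}. The same function determines where and how fast positive solutions of $-\Delta u+au=3u^{5-\eps}$ blow up. This was conjectured by Br\'ezis and Peletier \cite{BP} and proved by Frank, K\"onig and Kova\v{r}\'{\i}k \cite{FKK2}, for critical $a$, under the hypothesis that the zeros of $\phi_a$ are nondegenerate. For related results we refer to \cite{FKK1,KL}. On a closed three-manifold one defines $\phi_a$ using the geodesic distance, and $-\phi_a$ is known as the \emph{mass}. It decides existence and compactness for equations of Yamabe type \cite{Sc,LZ}.

In all these results the hypotheses and conclusions are stated in terms of $\phi_a$. However, $\phi_a$ depends on $a$ in a nonlinear and nonlocal way, and it has been computed only in very symmetric situations. One would like to know which functions occur as Robin functions, how much of $a$ they remember, and what the set of potentials satisfying \eqref{sob} looks like. We answer these questions here.

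We begin with closed manifolds, where there turns out to be no obstruction at all.

\begin{theorem}[Prescribed mass]\label{thm:closed}
Let $(M,g)$ be a closed connected Riemannian manifold of dimension three. For every $\psi\in C^\infty(M)$ there is exactly one $a\in C^\infty(M)$ such that $-\Delta_g+a$ is coercive and $\phi_a=\psi$. Thus $a\mapsto\phi_a$ is a bijection from the smooth coercive potentials onto $C^\infty(M)$.
\end{theorem}

In particular, there is a unique potential $a_g$ whose mass vanishes identically. By uniqueness and \eqref{conf} below, $-\Delta_g+a_g$ obeys the same transformation law as the conformal Laplacian. Unlike the latter, it is coercive in every conformal class. By the positive mass theorem \cite{SY,Sc}, the two operators coincide only for the conformal class of the round sphere.

We turn to domains in $\R^3$ and write $d(x)$ for the distance from $x$ to $\partial\Omega$.

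\begin{assumption}\label{ass}
The domain $\Omega\subset\R^3$ is convex, or it is bounded with $C^2$ boundary.
\end{assumption}

Let $\cS(\Omega)$ be the set of all $a\in C^\infty(\Omega)$ for which \eqref{sob} holds. No condition is imposed at the boundary or at infinity.

\begin{theorem}[Classification of sharp Sobolev inequalities]\label{thm:class}
Under Assumption \ref{ass}, the map $a\mapsto\phi_a$ is a bijection from $\cS(\Omega)$ onto $\{\psi\in C^\infty(\Omega):\psi\ge0\}$. If $a,b\in\cS(\Omega)$ and $\phi_a\ge\phi_b$, then $G_a\le G_b$ in $\Omega\times\Omega$, and $a\le b$ at every point where $\phi_a=\phi_b$.
\end{theorem}

\begin{corollary}\label{cor}
Under Assumption \ref{ass}, every $a\in\cS(\Omega)$ with $\mathcal N_a\neq\emptyset$ is critical. Every nonempty, relatively closed subset of $\Omega$ equals $\mathcal N_a$ for some smooth critical $a$.
\end{corollary}

Thus criticality puts no restriction on the behavior of $\phi_a$ near its zeros, apart from the sign. Nondegenerate zeros, as assumed in \cite{FKK2}, and arbitrarily degenerate ones all occur.

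The most degenerate case $\phi_a\equiv0$ is of particular interest. Benguria, Frank and Loss \cite{BFL} proved \eqref{sob} for $a=-1/(4x_3^2)$ on a half-space, and hence, by conformal invariance, on balls and their exteriors. They raised the problem of finding the appropriate inequality for general domains and proposed to look for a conformally covariant weight. The potential with vanishing Robin function provides such a weight.

\begin{theorem}[The optimal Hardy weight]\label{thm:weight}
To every domain $\Omega\subset\R^3$ one can assign a function $W_\Omega\ge0$ in $L^\infty_{\rm loc}(\Omega)$ such that
\begin{equation}\label{hsm}
\int_\Omega|\nabla u|^2\ge\int_\Omega W_\Omega\,u^2+S\Big(\int_\Omega u^6\Big)^{1/3}
\qquad\text{for all } u\in C_c^\infty(\Omega),
\end{equation}
and such that the following holds.
\begin{enumerate}
\item[(a)] If $\Omega\subset\Omega'$, then $W_\Omega\ge W_{\Omega'}$ in $\Omega$. If $\Theta$ is a M\"obius transformation with $\Theta(\Omega)\subset\R^3$ and conformal factor $|\Theta'|$, then $W_\Omega=|\Theta'|^2\,W_{\Theta(\Omega)}\circ\Theta$.
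\item[(b)] We have $W_\Omega\le d^{-2}$. If the ball $B_r(z)$ is disjoint from $\Omega$, then $W_\Omega(x)\ge r^2(|x-z|^2-r^2)^{-2}$.
\item[(c)] Under Assumption \ref{ass}, $W_\Omega$ is smooth and $\phi_{-W_\Omega}\equiv0$. If \eqref{hsm} holds with a locally bounded $W\ge W_\Omega$ in place of $W_\Omega$, then $W=W_\Omega$.
\item[(d)] Under Assumption \ref{ass}, every continuous $a$ satisfying \eqref{sob} obeys $a\le-W_\Omega$ on $\mathcal N_a$.
\end{enumerate}
\end{theorem}

For balls and half-spaces, $W_\Omega$ is the weight from \cite{BFL}. Let us note two by-products. For convex $\Omega$, letting $r\to\infty$ in (b) gives $W_\Omega\ge1/(4d^2)$. So \eqref{hsm} contains the three-dimensional case of the conjecture of Tertikas and Tintarev \cite{TT}; see also \cite{FL}. Moreover, (d) is the optimal form of the bound $a\le0$ on $\mathcal N_a$ from \cite{FKK1}. Together with (b) it gives $a<0$ on $\mathcal N_a$ for bounded $\Omega$, a question of Br\'ezis recorded in \cite{FKK2}.

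Three points are left open. We do not characterize those $\psi$ in Theorem \ref{thm:class} whose potential stays bounded near $\partial\Omega$, which is the class considered in \cite{FKK2}. We do not decide whether the weights built from the harmonic or the hyperbolic radius, which were suggested in \cite{BFL}, can be used in \eqref{hsm}. Finally, we make no claim about Sobolev inequalities on closed manifolds.

We now describe the proofs and their relation to earlier work. The derivative of $a\mapsto\phi_a$ is the integral operator with kernel $G_a(x,y)^2/(4\pi)$. In three dimensions this operator is elliptic of order $-1$, so $\phi_a=\psi$ should be regarded as a nonlinear, nonlocal equation of first order, with $a$ playing the role of a half-Laplacian of $\psi$. Such an equation can be solved globally if it has a maximum principle. The linear input is that the square of a Green's function satisfies the domination principle of potential theory. This is known for matrices \cite{Ch,DMS}, for Markov processes with continuous Green's function \cite{Ei} and for Brownian motion \cite{DDMSV}. Our Lemma \ref{lem:dom} is a version of this fact and rests on the same convexity idea.

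To use it, we study the penalized equation $a=1+K(\psi-\phi_a)$, which we solve by a monotone continuity method. The main difficulty is then a bound on $a$ that is independent of $K$. We obtain it by touching $\psi$ from above and below, at an arbitrary point, with Robin functions of uniformly bounded potentials. A separate bootstrap shows that the limit potential is smooth.

Equations of this type appear in physics as self-consistency conditions for the $n$-vector model at $n=\infty$. In that context Bray and Moore \cite{BM} found the solution $-1/(4x_3^2)$ on the half-space. A different problem, namely to make the mass constant by a conformal change of metric when the Green's function has a logarithmic singularity, was studied by Okikiolu \cite{Ok}. We are not aware of earlier results that prescribe the Robin function by means of the potential.

Section \ref{sec:comp} contains the comparison principle and Section \ref{sec:ex} the construction of the potential. The theorems are deduced in Section \ref{sec:proofs}. Standard facts on Green's functions are collected in Appendix \ref{app:green}, and the regularity result is proved in Appendix \ref{app:reg}.

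\section{A comparison principle}\label{sec:comp}

In this section $X$ is either $\R^3$ or a closed connected Riemannian three-manifold, and $\rho$ is its distance function. A \emph{domain} is a connected open subset of $X$. It is \emph{regular} if it is relatively compact and has smooth, possibly empty, boundary. In particular, a closed $X$ is a regular domain and $X\Subset X$.

For regular $D$ and $a\in L^\infty(D)$, let $\mu_D(a)$ be the lowest Dirichlet eigenvalue of $-\Delta+a$, and let
$$
\cC(D):=\{a\in L^\infty(D):\ \mu_D(a)>0\}.
$$
For $a\in\cC(D)$ we put $R_a:=(-\Delta+a)^{-1}$ and denote by $G_a^D$ the kernel of $4\pi R_a$.

Let $\Omega$ be any domain and $a\in L^\infty_{\rm loc}(\Omega)$. A \emph{fundamental solution} for $a$ is a symmetric function $\Gamma\ge0$ on $\Omega\times\Omega$, continuous off the diagonal and locally bounded by $C/\rho$, with $(-\Delta+a)\Gamma(\cdot,y)=4\pi\delta_y$ for all $y$. By Appendix \ref{app:green}, $1/\rho-\Gamma$ extends continuously to the diagonal. We call its restriction to the diagonal the \emph{Robin function} of $\Gamma$, and we write $\phi_a^D$ for that of $G_a^D$.

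We say that $a$ is \emph{admissible} in $\Omega$ if $a\in\cC(D)$ for all regular $D\Subset\Omega$ and if
$$
G_a:=\sup_{D\Subset\Omega}G_a^D
$$
is locally integrable. Then $G_a$ is the smallest fundamental solution, and along an exhaustion of $\Omega$ the functions $\phi_a^D$ decrease locally uniformly to its Robin function $\phi_a$. If $\Omega$ is regular and $a\in\cC(\Omega)$, then $G_a=G_a^\Omega$. We omit the superscript $D$ when it is clear.

The following proposition is the main result of this section.

\begin{proposition}\label{prop:comp}
Let $a$ be admissible in $\Omega$ and let $b$ be admissible in $\Omega'\supset\Omega$. If $\phi_a\ge\phi_b$ almost everywhere on $\{x\in\Omega:a(x)<b(x)\}$, then $G_a\le G_b$ in $\Omega\times\Omega$. In particular, $\phi_a\ge\phi_b$ in all of $\Omega$.
\end{proposition}

\subsection{The linearized problem}

We fix a regular $D$ and $c\in\cC(D)$, and set
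$$
\sG w(x):=\frac1{4\pi}\int_DG_c(x,z)^2\,w(z)\,dz .
$$
By Lemma \ref{lem:green}, $\sG$ is compact from $L^\infty(D)$ to $C(\overline D)$, and it is the derivative at $c$ of the map $a\mapsto\phi_a$.

\begin{lemma}\label{lem:dom}
Let $f_1,f_2,\nu\in L^\infty(D)$ be nonnegative and let $u_i=R_cf_i$. If $\sG\nu\le u_1u_2$ almost everywhere on $\{\nu>0\}$, then $\sG\nu\le u_1u_2$ in $D$.
\end{lemma}

\begin{proof}
The set $O:=\{\sG\nu>u_1u_2\}$ is open and $\nu=0$ almost everywhere in $O$. Suppose that $x_0\in O$, and put
$$
m:=\sG\nu(x_0)^{1/2}>0,\qquad p:=R_c\big(G_c(x_0,\cdot)\nu\big).
$$
Then $p(x_0)=m^2$ and, by the Schwarz inequality, $p\le m(\sG\nu)^{1/2}$. For $t>0$ let $q:=p-\frac m2(tu_1+t^{-1}u_2)$. This function is continuous and belongs to $H^1_0(D)$. Outside $O$ we have $p\le m(u_1u_2)^{1/2}$ and hence $q\le0$. Therefore $q_+\nu=0$ almost everywhere, and
$$
\int_D\big(|\nabla q_+|^2+cq_+^2\big)\le\int_D q_+\,G_c(x_0,\cdot)\,\nu=0 .
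$$
Thus $q\le0$ in $D$. Evaluating at $x_0$ and optimizing in $t$ gives $m^2\le u_1(x_0)u_2(x_0)$, which contradicts $x_0\in O$.
\end{proof}

\begin{lemma}\label{lem:lin}
Let $0\le K\in L^\infty(D)$. If $w\in L^\infty(D)$ and $w+K\sG w\ge0$, then
\begin{equation}\label{offdiag}
\int_DG_c(x,z)\,G_c(z,y)\,w(z)\,dz\ge0\qquad\text{for all }x,y\in D .
\end{equation}
Moreover, $1+K\sG$ is invertible on $L^\infty(D)$.
\end{lemma}

\begin{proof}
Let $h=u_1u_2$ with $u_i$ as in Lemma \ref{lem:dom}. The map $\nu\mapsto K(h-\sG\nu)_+$ is continuous and compact on $L^\infty(D)$ and preserves the set $\{0\le\nu\le\|Kh\|_\infty\}$. By Schauder's theorem it has a fixed point $\nu$. Since $\sG\nu<h$ on $\{\nu>0\}$, Lemma \ref{lem:dom} gives $\sG\nu\le h$ everywhere. Hence $\nu=K(h-\sG\nu)$ and, by the symmetry of $\sG$,
$$
\int_Dhw=\int_D(h-\sG\nu)\,w+\int_D\nu\,\sG w=\int_D(h-\sG\nu)(w+K\sG w)\ge0 .
$$
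This says that the left side of \eqref{offdiag}, which is continuous in $(x,y)$, has nonnegative integral against $f_1(x)f_2(y)$. As $f_1,f_2\ge0$ are arbitrary, \eqref{offdiag} follows.

If $w+K\sG w=0$, then \eqref{offdiag} with $x=y$, applied to $\pm w$, gives $\sG w=0$ and so $w=0$. Invertibility follows from the Fredholm alternative.
\end{proof}

\subsection{The penalized equation}

\begin{lemma}\label{lem:pen}
Let $D$ be regular, let $b\in\cC(D)$ and let $K,f\in L^\infty(D)$ be nonnegative. Then there is exactly one $c\in\cC(D)$ with
$$
c-b+K(\phi_c-\phi_b)=f ,
$$
and it satisfies $G_c\le G_b$.
\end{lemma}

\begin{proof}
Let $\Phi(c)$ denote the left side of the equation.

\emph{Step 1.} We show that $\Phi$ is injective. Let $\Phi(c)=\Phi(c')$ and $w=c-c'$. Expand $G_{c'}=\sum_n\gamma_n\,e_n\otimes e_n$ in $L^2(D\times D)$, where $\gamma_n>0$. By \eqref{res},
$$
\int_Dw\,(\phi_c-\phi_{c'})=\frac1{4\pi}\iint w(x)\,G_c(x,z)\,G_{c'}(x,z)\,w(z)
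=\sum_n\gamma_n\int_D we_n\,R_c(we_n)\ge0 .
$$
Since $w=-K(\phi_c-\phi_{c'})$, the left side equals $-\int_DK(\phi_c-\phi_{c'})^2$. So this integral vanishes, and $w=0$.

\emph{Step 2.} By Step 1 and Lemmas \ref{lem:green} and \ref{lem:lin}, $\Phi$ is a $C^1$ diffeomorphism from $\cC(D)$ onto an open subset of $L^\infty(D)$, and $\Phi(b)=0$. Let $[0,T)$ be the maximal interval on which $c_t:=\Phi^{-1}(tf)$ is defined. We have $\dot c_t+K\sG\dot c_t=f\ge0$, with $\sG$ formed from $c_t$. By \eqref{res} and \eqref{offdiag}, $G_{c_t}(x,y)$ is nonincreasing in $t$. In particular,
$$
G_{c_t}\le G_b,\qquad \phi_{c_t}\ge\phi_b,\qquad \mu_D(c_t)\ge\mu_D(b),
$$
where the last inequality holds because $1/\mu_D(c)$ is the norm of $R_c$ on $L^2(D)$.

Suppose that $T<\infty$. The equation gives $c_t\le m:=\|b\|_\infty+T\|f\|_\infty$. Hence $\phi_{c_t}\le\phi_m$, and the equation gives $c_t\ge b-K(\phi_m-\phi_b)$. So $c_t$ is bounded in $L^\infty(D)$. By Lemma \ref{lem:green} the functions $\phi_{c_t}-\phi_b$ are equicontinuous on $\overline D$. Being monotone in $t$, they converge uniformly as $t\to T$. By the equation, $c_t$ converges in $L^\infty(D)$, and the limit $c_T$ lies in $\cC(D)$ and satisfies $\Phi(c_T)=Tf$. Since the range of $\Phi$ is open, this contradicts the maximality of $T$. Thus $T=\infty$ and we can take $c=c_1$.
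\end{proof}

\subsection{Proof of Proposition \ref{prop:comp}}

Fix $\eps>0$ and regular domains $D\Subset D_1\Subset\Omega$. By \eqref{res} there is $\delta>0$ with
$$
\phi^{D_1}_{a+\eps}\ge\phi_a^{D_1}+3\delta\ge\phi_a+3\delta\qquad\text{on }\overline D .
$$
Choose a regular $D'$ with $D_1\Subset D'\Subset\Omega'$ and $\phi_b^{D'}\le\phi_b+\delta$ on $\overline D$. On $D'$ we consider the potentials
$$
a_n':=(a+\eps)1_{D_1}+n1_{D'\setminus D_1},\qquad
a_n:=(a+\eps)1_{D_1}+n1_{D'\setminus D}\ \ge a_n' .
$$
The quadratic forms of $-\Delta+a_n'$ increase to that of $-\Delta+a+\eps$ on $H^1_0(D_1)$. By monotone convergence of forms and Rellich's lemma, the lowest eigenvalues converge, so $a_n'\in\cC(D')$ for large $n$, and the resolvents converge as well. Thus $G^{D'}_{a_n'}$ decreases to $G^{D_1}_{a+\eps}$ in $D_1\times D_1$, and by Lemma \ref{lem:diff} the difference tends to zero locally uniformly.

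We fix $n$ so large that $\phi^{D'}_{a_n'}\ge\phi_a+2\delta$ on $\overline D$ and $a_n\ge b$ on $D'\setminus D$. The set $\{a_n<b\}$ is then contained in $D\cap\{a<b\}$, and almost everywhere on it
$$
\phi^{D'}_{a_n}\ge\phi^{D'}_{a'_n}\ge\phi_a+2\delta\ge\phi_b+2\delta\ge\phi_b^{D'}+\delta .
$$
With $K:=\delta^{-1}(b-a_n)_+$ it follows that $f:=a_n-b+K(\phi^{D'}_{a_n}-\phi_b^{D'})$ is nonnegative. Lemma \ref{lem:pen} gives $G^{D'}_{a_n}\le G_b^{D'}$. Since $a_n=a+\eps$ in $D$, we conclude that
$$
G^D_{a+\eps}\le G^{D'}_{a_n}\le G_b^{D'}\le G_b .
$$
It remains to let $\eps\to0$ and to exhaust $\Omega$ by domains $D$. \qed

\medskip

The next lemma converts an inequality between Green's functions into one between potentials.

\begin{lemma}\label{lem:touch}
Let $\Gamma\le\Gamma'$ be fundamental solutions near $x_0$ for continuous potentials $a$ and $a'$. If their Robin functions agree at $x_0$, then $a(x_0)\le a'(x_0)$.
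\end{lemma}

\begin{proof}
The function $E=\Gamma'(\cdot,x_0)-\Gamma(\cdot,x_0)$ is continuous and nonnegative, and $E(x_0)=0$. Near $x_0$ we have
$$
\Delta E=a'\Gamma'(\cdot,x_0)-a\Gamma(\cdot,x_0)=\frac{a'(x_0)-a(x_0)+o(1)}{\rho(\cdot,x_0)} .
$$
If $a'(x_0)<a(x_0)$, then $\Delta E<0$ near $x_0$, contrary to the strong minimum principle.
\end{proof}

\section{Construction of the potential}\label{sec:ex}

In this section $M$ is a closed connected Riemannian three-manifold. We prove the following existence result, in which $\Omega=M$ is allowed.

\begin{proposition}\label{prop:ex}
Let $\Omega\subset M$ be a domain and let $\psi\in C^\infty(\Omega)$ be bounded from below. Then there are an admissible $a\in C^\infty(\Omega)$ and a fundamental solution $\Gamma$ for $a$ whose Robin function is $\psi$. Moreover, $\Gamma\le G_b$ whenever $b$ is admissible in a domain containing $\Omega$ and satisfies $b\le1$ and $\phi_b\le\psi$ in $\Omega$.
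\end{proposition}

\subsection{The approximate solutions}

Let $D_0\Subset D_1\Subset\cdots$ be regular domains exhausting $\Omega$, with $D_j=M$ if $\Omega=M$. Put $K_j:=j1_{D_{j-1}}$. We claim that there is $c_j\in\cC(D_j)$ with
\begin{equation}\label{cj}
c_j=1+K_j\,(\psi-\phi_j)\quad\text{in }D_j,\qquad\text{where }\phi_j:=\phi^{D_j}_{c_j} .
\end{equation}
Indeed, by Lemma \ref{lem:green}(c) there is a constant $b\le1$ in $\cC(D_j)$ with $\phi^{D_j}_b\le\psi$ on $D_{j-1}$. We apply Lemma \ref{lem:pen} with $f=1-b+K_j(\psi-\phi_b^{D_j})\ge0$.

We write $G_j:=G^{D_j}_{c_j}$. Let $b$ now be as in Proposition \ref{prop:ex}. On $\{c_j<b\}$ we have $c_j<1$, and so $\phi_j>\psi\ge\phi_b$ by \eqref{cj}. Proposition \ref{prop:comp} gives
\begin{equation}\label{upper}
G_j\le G_b\qquad\text{in }D_j\times D_j .
\end{equation}
By Lemma \ref{lem:green}(c) we can fix a constant $\eps\in(0,1]$ with
\begin{equation}\label{base}
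\phi_\eps^M\le\inf_\Omega\psi-3\qquad\text{on }M .
\end{equation}
In particular, $G_j\le G_\eps^M\le C/\rho$ for all $j$.

\subsection{Barriers}

The next lemma produces Robin functions that touch a given function at a given point. The essential feature is that the bound $\Lambda$ does not depend on this point.

\begin{lemma}\label{lem:barrier}
Let $D$ be regular, let $b\in\cC(D)$ be constant and let $\sigma\in\{\pm1\}$. Let $O\subset D$ be open and let $\psi\in C^\infty(O)$ satisfy $\sigma(\psi-\phi_b)\ge3$ in $O$. Then for every $x_*\in O$ there are a neighborhood $U$ of $x_*$, a compact set $E\subset O$ and $\Lambda<\infty$ with the following property. For all $x_0\in U$ and $\tau\in[0,1]$ there is $w$, supported in $E$, such that $0\le\sigma w\le\Lambda$, $b+w\in\cC(D)$ and
$$
\sigma(\psi-\phi_{b+w})\ge\tau\quad\text{in }O,\qquad\text{with equality at }x_0 .
$$
\end{lemma}

\begin{proof}
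Fix a nonnegative, radially nonincreasing $\eta\in C_c^\infty(\R^3)$, supported in the unit ball, such that
$$
I(z):=\frac1{4\pi}\int_{\R^3}\frac{\eta(z')}{|z-z'|^2}\,dz'\qquad\text{satisfies}\qquad I(0)=1 .
$$
The function $I$ is smooth, radial and strictly decreasing. An integration by parts gives $\Delta I(0)=\frac1{2\pi}\int\eta'(|z|)|z|^{-3}\,dz<0$. Hence there is $\delta>0$ such that $D^2I$ is negative definite for $|z|\le2\delta$.

Let $U\Subset O$ be a small ball around $x_*$. For $x_0\in U$ and $\tau\in[0,1]$, the number $\ell:=\sigma(\psi-\phi_b)(x_0)-\tau$ lies in a fixed interval $[2,L]$. We use rescaled normal coordinates $x=\exp_{x_0}(rz)$ and put
$$
w(x):=\sigma\,s\,r^{-1}\,\eta(z-\xi),\qquad |s-\ell|\le1,\quad|\xi|\le1 .
$$
All estimates below are uniform in $x_0$, $\tau$, $s$ and $\xi$.

\emph{Step 1.} We expand $\phi_{b+w}$ for small $r$. Since $G_b\le C/\rho$, the operator $|w|^{1/2}R_b|w|^{1/2}$ has norm $\mathcal O(r)$ on $L^2(D)$. So $b+w\in\cC(D)$, and $\phi_{b+w}-\phi_b$ is given by the series \eqref{series}. Its terms satisfy
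$$
|T_n(x)|\le(Cr)^{n-1}\int_D|w|\,G_b(x,\cdot)^2\le C(Cr)^{n-1}\big(1+\rho(x,x_0)/r\big)^{-2}.
$$
Consequently, $F:=\sigma(\psi-\phi_{b+w})-\tau$ satisfies $F\ge2-C(1+\rho(\cdot,x_0)/r)^{-2}$ in $O$. We fix $R>\delta$, independent of $r$, such that $F>0$ wherever $\rho(\cdot,x_0)\ge Rr$.

By \eqref{had}, the kernel $k_r(z,z'):=r\,G_b(\exp_{x_0}(rz),\exp_{x_0}(rz'))$ satisfies, on bounded sets,
$$
\Big|(\partial_z+\partial_{z'})^\beta\Big(k_r(z,z')-\frac1{|z-z'|}\Big)\Big|\le\frac{Cr}{|z-z'|},\qquad|\beta|\le2 .
$$
In the variable $z$, the term $T_n$ is $r^{n-1}$ times an integral of the form \eqref{chain}. Its kernels are $k_r$, and its functions $f_i$ are bounded in $C^2$ and supported in $\{|z|\le2\}$. By the differentiation rule stated after \eqref{chain}, in $C^2(\{|z|\le R\})$ we have
$$
T_1=\sigma s\,I(\cdot-\xi)+\mathcal O(r),\qquad \|T_n\|_{C^2}\le Cn^2(Cr)^{n-1}.
$$
Since $\psi$ and $\phi_b$ are smooth, we obtain
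\begin{equation}\label{Fexp}
F(z)=\ell-s\,I(z-\xi)+\mathcal O(r)\qquad\text{in }C^2(\{|z|\le R\}).
\end{equation}

\emph{Step 2.} We choose the parameters. The map
$$
(s,\xi)\mapsto\big(\ell-sI(-\xi),\,-s\nabla I(-\xi)\big)\in\R^4
$$
has a nondegenerate zero at $(\ell,0)$. The map $(s,\xi)\mapsto(F(0),\nabla F(0))$ is continuous and, by \eqref{Fexp}, differs from the previous one by $\mathcal O(r)$. By degree theory, for small $r$ it has a zero, and this zero can be chosen to tend to $(\ell,0)$ uniformly as $r\to0$.

For these parameters and small $r$, \eqref{Fexp} shows that $F$ is convex on $\{|z|\le\delta\}$. Since $F(0)=0$ and $\nabla F(0)=0$, we get $F\ge0$ there. On $\{\delta\le|z|\le R\}$ we have $F=\ell(1-I(z))+o(1)>0$. Thus $F\ge0$ in $O$ and $F(x_0)=0$. It remains to fix one sufficiently small $r$ and to put $\Lambda:=(L+1)r^{-1}\|\eta\|_\infty$.
\end{proof}

\subsection{The bound on $c_j$}

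\begin{lemma}\label{lem:bound}
Every $x_*\in\Omega$ has a neighborhood on which $c_j$ is bounded uniformly for all large $j$.
\end{lemma}

\begin{proof}
\emph{Upper bound.} By \eqref{base}, Lemma \ref{lem:barrier} applies with $D=M$, $O=\Omega$, $b=\eps$ and $\sigma=1$. Let $j\ge\Lambda$ be so large that $U\cup E\subset D_{j-1}$. For $x_0\in U$ take the function $w$ corresponding to $\tau=\Lambda/j$.

Outside $D_{j-1}$ we have $c_j=1\ge\eps+w$. Hence on $\{c_j<\eps+w\}$ equation \eqref{cj} gives $j(\psi-\phi_j)<\Lambda$, and so
$$
\phi_j>\psi-\tau\ge\phi^M_{\eps+w}.
$$
By Proposition \ref{prop:comp}, $\phi_j(x_0)\ge\phi^M_{\eps+w}(x_0)=\psi(x_0)-\Lambda/j$. This means that $c_j(x_0)\le1+\Lambda$.

\emph{Lower bound.} Let $B\Subset\Omega$ be a small ball around $x_*$. For $x\in B$, the function $G_1^M(\cdot,x)-G_1^B(\cdot,x)$ solves $(-\Delta+1)u=0$ in $B$, with boundary values at least $c/\operatorname{diam}B$. By the maximum principle, $\phi_1^B\ge\phi_1^M+c'/\operatorname{diam}B$ in $B$. We can therefore fix $B$ such that $\phi_1^B\ge\psi+3$ in $B$.

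We apply Lemma \ref{lem:barrier} with $D=O=B$, $b=1$ and $\sigma=-1$, which gives new $U$ and $\Lambda$. Let $j\ge\Lambda$ be so large that $B\subset D_{j-1}$, and take $x_0\in U$ and $\tau=\Lambda/j$. On the subset of $B$ where $1+w<c_j$, we have $j(\psi-\phi_j)>-\Lambda$, and so
$$
\phi^B_{1+w}\ge\psi+\tau>\phi_j .
$$
By Proposition \ref{prop:comp}, $\phi_j(x_0)\le\phi^B_{1+w}(x_0)=\psi(x_0)+\Lambda/j$. This means that $c_j(x_0)\ge1-\Lambda$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:ex}}

By Lemma \ref{lem:bound} and \eqref{cj}, $\phi_j\to\psi$ locally uniformly in $\Omega$. Along a subsequence, $c_j$ converges weakly-$*$ on compact sets to some $a\in L^\infty_{\rm loc}(\Omega)$.

Let $D\Subset\Omega$ be regular. For large $j$ we have $G^D_{c_j}\le G_j\le C/\rho$. So $\mu_D(c_j)$ is bounded below by a positive constant, and $a\in\cC(D)$. Moreover, $G^D_{c_j}-G_1^D$ is bounded and equicontinuous by Lemma \ref{lem:green}, and $G_j-G^D_{c_j}$ is precompact in $C_{\rm loc}(D\times D)$ by Lemma \ref{lem:diff}. Hence, along a further subsequence, $1/\rho-G_j$ converges locally uniformly in $\Omega\times\Omega$.

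The limit $\Gamma$ of $G_j$ is a fundamental solution for $a$, because $G_j(\cdot,y)$ converges strongly in $L^1_{\rm loc}$ and $c_j$ converges weakly-$*$. Its Robin function is $\psi$. The maximum principle gives $G_a^D\le\Gamma$ for all $D$, so $a$ is admissible. The bound $\Gamma\le G_b$ follows from \eqref{upper}. Finally, $a$ is smooth by Proposition \ref{prop:reg}. \qed

\section{Proof of the main results}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:closed}}

If $a$ is smooth, then so is $\phi_a$, by Proposition \ref{prop:reg}. Given $\psi$, we apply Proposition \ref{prop:ex} with $\Omega=M$. Here admissibility means coercivity. Since $\Gamma(\cdot,y)-G_a(\cdot,y)$ lies in the kernel of $-\Delta_g+a$, we have $\Gamma=G_a$, and therefore $\phi_a=\psi$.

If $\phi_a=\phi_b$, then Proposition \ref{prop:comp}, applied in both directions, gives $G_a=G_b$. Subtracting the equations for these two functions yields $a=b$. \qed

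\subsection{The Sobolev inequality and the Green's function}

In the rest of this section $\Omega$ is a domain in $\R^3$. We need the theorem of Br\'ezis and Druet for potentials that are only locally bounded. The last step of the following proof is the duality argument of \cite{BFL}.

\begin{lemma}\label{lem:sob}
For $a\in L^\infty_{\rm loc}(\Omega)$ the following are equivalent.
\begin{enumerate}
\item[(i)] Inequality \eqref{sob} holds.
\item[(ii)] $a$ is admissible and $\phi_a\ge0$.
\item[(iii)] $a$ is admissible and $G_a(x,y)\le|x-y|^{-1}$ for all $x,y\in\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
That (ii) implies (iii) is Proposition \ref{prop:comp} with $\Omega'=\R^3$ and $b=0$.

Assume (i) and let $D\Subset\Omega$ be regular. Then $a\in\cC(D)$ and, by duality,
\begin{equation}\label{dual}
\int_Df\,R_af\le S^{-1}\|f\|_{6/5}^2 .
\end{equation}
Let $U(y)=\lambda^{1/2}(1+\lambda^2|y-x|^2)^{-1/2}$ with $x\in D$. It satisfies $-\Delta U=3U^5$, $\int U^5=\frac{4\pi}3\lambda^{-1/2}$ and $\frac13\int U^6=S^{-1}\|U^5\|_{6/5}^2$, the integrals being over $\R^3$. Let $f$ be the restriction of $U^5$ to a fixed ball $B\Subset D$ centered at $x$. Since $\int_{B^c}U^6=\mathcal O(\lambda^{-3})$ and since $|y-y'|^{-1}-G^D_a(y,y')$ is continuous,
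$$
\int_Df\,R_af=S^{-1}\|U^5\|_{6/5}^2-\frac{4\pi}9\,\phi_a^D(x)\,\lambda^{-1}+o(\lambda^{-1})
\qquad\text{as }\lambda\to\infty .
$$
Comparing with \eqref{dual} gives $\phi_a^D\ge0$. By the implication already proved, $G_a^D\le|x-y|^{-1}$. Since $D$ is arbitrary, (ii) follows.

Finally, (iii) and the dual form of the Sobolev inequality on $\R^3$ give \eqref{dual} for every regular $D\Subset\Omega$. For $u\in C_c^\infty(D)$ and $f=u^5$, the Schwarz inequality yields
$$
\Big(\int u^6\Big)^2\le\int\big(|\nabla u|^2+au^2\big)\,\int f R_af\le S^{-1}\Big(\int u^6\Big)^{5/3}\int\big(|\nabla u|^2+au^2\big),
$$
which is (i).
\end{proof}

\subsection{Behavior at the boundary}

We have to show that the fundamental solution from Proposition \ref{prop:ex} is the Green's function. For this we use the following criterion.

\begin{lemma}\label{lem:min}
Let $\Omega$ satisfy Assumption \ref{ass} or be the exterior of a ball, and let $a$ be admissible. Let $\Gamma\le|x-y|^{-1}$ be a fundamental solution for $a$. Suppose that for all $y\in\Omega$ and $R>0$ there is $C$ such that
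\begin{equation}\label{decay}
\Gamma(x,y)\le C\,d(x)^{1/2}\qquad\text{if }|x|\le R\text{ and }d(x)\le d(y)/2 .
\end{equation}
Then $\Gamma=G_a$. For $\Omega=\R^3$, condition \eqref{decay} is not needed.
\end{lemma}

\begin{proof}
The function $h=\Gamma(\cdot,y)-G_a(\cdot,y)$ solves $(-\Delta+a)h=0$ and satisfies $0\le h\le\Gamma(\cdot,y)$. By Lemma \ref{lem:sob}, inequality \eqref{sob} holds. Applied to $\chi h$, with $\chi$ Lipschitz and compactly supported in $\Omega$, it gives
$$
S\|\chi h\|_6^2\le\int_\Omega h^2|\nabla\chi|^2 .
$$
We take $\chi=\chi_1\chi_2$. Here $\chi_1$ equals $1$ on $B_{R/2}(0)$, vanishes outside $B_R(0)$ and satisfies $|\nabla\chi_1|\le C/R$. The function $\chi_2$ equals $0$ for $d\le t^2$, equals $1$ for $d\ge t$, and is affine in $\log d$ in between.

For the domains under consideration, the set $\{x\in\Omega\cap B_R(0):d(x)<s\}$ has measure at most $C_Rs$. By \eqref{decay}, the contribution of $\nabla\chi_2$ is therefore at most $C_R/|\log t|$. Since $h\le|x-y|^{-1}$, the contribution of $\nabla\chi_1$ is $\mathcal O(R^{-1})$. Letting $t\to0$ and then $R\to\infty$ gives $h=0$.
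\end{proof}

Next, we record the effect of a conformal change $\tilde g=v^4g$. If $\tilde a=v^{-4}(a-v^{-1}\Delta_gv)$, then $(-\Delta_{\tilde g}+\tilde a)f=v^{-5}(-\Delta_g+a)(vf)$. The distances are related by $\tilde\rho=v(x)v(y)\rho\,(1+\mathcal O(\rho^2))$. Hence fundamental solutions and their Robin functions transform according to
\begin{equation}\label{conf}
\tilde\Gamma(x,y)=\frac{\Gamma(x,y)}{v(x)v(y)},\qquad\tilde\phi=v^{-2}\phi .
\end{equation}

On the half-space, the potential $-1/(4x_3^2)$ has the fundamental solution $|x-y|^{-1}\big(1+|x-y|^2/(4x_3y_3)\big)^{-1/2}$; see \cite{BFL}. Let $B=B_r(z)$. By a M\"obius transformation we find, both in $B$ and in its exterior, the potential $-V_B$ and the fundamental solution $\Gamma_B$ given by
\begin{equation}\label{ball}
V_B(x):=\frac{r^2}{(|x-z|^2-r^2)^2},\qquad
\Gamma_B(x,y):=\frac{\big(1+\sqrt{V_B(x)V_B(y)}\,|x-y|^2\big)^{-1/2}}{|x-y|}.
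\end{equation}
On a regular, compactly contained subdomain, $\Gamma_B(\cdot,y)$ with a pole $y$ outside its closure is a strictly positive solution. So $-V_B$ is coercive there, and by the maximum principle it is admissible. Lemma \ref{lem:min} shows that $\Gamma_B=G_{-V_B}$, and from \eqref{ball} we read off that $\phi_{-V_B}\equiv0$.

\subsection{Proof of Theorem \ref{thm:class} and Corollary \ref{cor}}

By Lemma \ref{lem:sob} and Proposition \ref{prop:reg}, $\phi_a$ is smooth and nonnegative for $a\in\cS(\Omega)$. The last sentence of the theorem follows from Proposition \ref{prop:comp} and Lemma \ref{lem:touch}, and it implies injectivity.

To prove surjectivity, let $0\le\psi\in C^\infty(\Omega)$. We regard $\Omega$ as a subset of the unit sphere $\mathbb S^3$, whose metric is $v^4dx^2$ with $v^2=2/(1+|x|^2)$. A Euclidean potential $b$ corresponds to the potential $\frac34+v^{-4}b$ on the sphere, which is at most $1$ if $b\le0$. We apply Proposition \ref{prop:ex} to $v^{-2}\psi$ and transform back by \eqref{conf}. This gives an admissible $a\in C^\infty(\Omega)$ and a fundamental solution $\Gamma$ with Robin function $\psi$ such that
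$$
\Gamma\le|x-y|^{-1},\qquad\Gamma\le\Gamma_B\quad\text{for every ball $B$ disjoint from }\Omega .
$$

Under Assumption \ref{ass} there is $r>0$ such that every boundary point is touched by a ball of radius $r$ disjoint from $\Omega$. Given $x$, we choose such a ball $B=B_r(z)$ at a boundary point nearest to $x$. Then
$$
V_B(x)^{1/2}\ge\frac r{d(x)(2r+d(x))},\qquad V_B(y)^{1/2}\ge\frac r{|y-z|^2}.
$$
Since $\Gamma_B(x,y)\le|x-y|^{-2}(V_B(x)V_B(y))^{-1/4}$, we obtain \eqref{decay}. By Lemma \ref{lem:min}, $\Gamma=G_a$ and so $\phi_a=\psi$. By Lemma \ref{lem:sob}, $a\in\cS(\Omega)$. This proves the theorem.

For the corollary, let $a\in\cS(\Omega)$ and $x_0\in\mathcal N_a$. Suppose that a continuous $\tilde a\le a$ satisfies \eqref{sob}. For regular $D\Subset\Omega$ containing $x_0$, formula \eqref{res} and $G^D_{\tilde a}\ge G^D_a$ give
$$
\phi_a^D(x_0)-\phi^D_{\tilde a}(x_0)\ge\frac1{4\pi}\int_DG_a^D(x_0,\cdot)^2\,(a-\tilde a).
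$$
As $D$ exhausts $\Omega$, the left side tends to $-\phi_{\tilde a}(x_0)\le0$ while the right side increases. Hence $\tilde a=a$, and $a$ is critical. The second assertion follows because every relatively closed set is the zero set of a nonnegative smooth function. \qed

\subsection{Proof of Theorem \ref{thm:weight}}

Suppose first that Assumption \ref{ass} holds. Let $-W_\Omega\in\cS(\Omega)$ be the potential with vanishing Robin function. Then \eqref{hsm} holds.

Let $a\in L^\infty_{\rm loc}(\Omega)$ satisfy \eqref{sob}. By Lemma \ref{lem:sob} and Proposition \ref{prop:comp}, $G_a\le G_{-W_\Omega}$. If $a$ is continuous, Lemma \ref{lem:touch} gives (d). If $a\le-W_\Omega$, then also $G_a\ge G_{-W_\Omega}$. So the two Green's functions agree and $a=-W_\Omega$, which gives (c).

Next, let $b$ be a continuous admissible potential with $\phi_b\equiv0$ in a domain containing $\Omega$. Proposition \ref{prop:comp} and Lemma \ref{lem:touch} give $W_\Omega\ge-b$. Choosing $b=0$ on $\R^3$, $b=-W_{\Omega'}$, and $b=-V_B$ on the exterior of $B$, we obtain the nonnegativity of $W_\Omega$, its monotonicity and the lower bound in (b). For a ball we have $W_B=V_B$ by uniqueness. So monotonicity, applied to balls in $\Omega$ centered at $x$, gives $W_\Omega(x)\le d(x)^{-2}$. For regular domains $D$ with $\Theta(\overline D)\subset\R^3$, covariance follows from uniqueness and \eqref{conf}, since $v=|\Theta'|^{1/2}$ is harmonic.

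For an arbitrary domain we define
$$
W_\Omega:=\inf\{W_D:\ D\Subset\Omega\text{ regular}\}.
$$
This is a decreasing limit along any exhaustion. Inequality \eqref{hsm} and properties (a) and (b) carry over from the domains $D$. If Assumption \ref{ass} holds, the infimum is at least as large as the weight defined before and satisfies \eqref{hsm}. By (c) the two definitions agree almost everywhere. \qed

\appendix

\section{Properties of the Green's functions}\label{app:green}

We work in the setting of Section \ref{sec:comp}.

\begin{lemma}\label{lem:green}
Let $D$ be regular and $a,b\in\cC(D)$.
\begin{enumerate}
\item[(a)] We have $0<G_a\le C/\rho$ in $D\times D$, and $x\mapsto G_a(x,\cdot)$ is continuous from $\overline D$ to $L^2(D)$. The constant and the modulus of continuity depend only on $D$ and on upper bounds for $\|a\|_\infty$ and $1/\mu_D(a)$.
\item[(b)] We have
\begin{equation}\label{res}
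G_b(x,y)-G_a(x,y)=\frac1{4\pi}\int_DG_a(x,z)\,G_b(z,y)\,(a-b)(z)\,dz .
\end{equation}
For $x=y$ the left side is $\phi_a(x)-\phi_b(x)$. The map $a\mapsto G_a-G_b$ is of class $C^1$ from the open set $\cC(D)\subset L^\infty(D)$ to $C(\overline D\times\overline D)$.
\item[(c)] If the constant $b$ decreases to $-\mu_D(0)$, then $\phi_b\to-\infty$ uniformly on compact subsets of $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Positivity follows from the maximum principle, and the rest of (a) is classical for $a=1$. In general,
$$
G_a(x,\cdot)=G_1(x,\cdot)-R_a\big((a-1)G_1(x,\cdot)\big),
$$
which gives the assertion about $L^2(D)$ and shows that $G_a(x,\cdot)\in L^2(D)$ depends smoothly on $a$, uniformly in $x$. Formula \eqref{res} is the resolvent identity. With the Schwarz inequality it gives the rest of (b) and the boundedness of $G_a-G_1$, which completes (a).

For (c), let $\mu=\mu_D(0)$ and let $e>0$ be the corresponding normalized eigenfunction. Expanding \eqref{res} in eigenfunctions gives, for constant $b<1$,
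$$
\phi_1(x)-\phi_b(x)\ge\frac{4\pi(1-b)\,e(x)^2}{(\mu+b)(\mu+1)} .\qedhere
$$
\end{proof}

\begin{lemma}\label{lem:diff}
The difference $E$ of two fundamental solutions for $a$ in $\Omega$ satisfies
\begin{equation}\label{six}
\big(-\Delta_x-\Delta_y+a(x)+a(y)\big)E=0\qquad\text{in }\Omega\times\Omega
\end{equation}
and is continuous. A family of such differences that is bounded in $L^1_{\rm loc}$, with potentials bounded in $L^\infty_{\rm loc}$, is precompact in $C_{\rm loc}(\Omega\times\Omega)$.
\end{lemma}

\begin{proof}
The function $E$ lies in $L^2_{\rm loc}$ and solves the homogeneous equation in each variable. This gives \eqref{six}. The rest is interior elliptic regularity in six dimensions.
\end{proof}

For smooth $b$, Hadamard's construction \cite[Section 17.4]{Ho} shows that near the diagonal
\begin{equation}\label{had}
G_b(x,y)=\frac{A(x,y)}{\rho(x,y)}+B(x,y),\qquad A=1+\mathcal O(\rho^2),
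\end{equation}
with smooth functions $A$ and $B$. No logarithm occurs since the dimension is odd. In particular, $\phi_b(x)=-B(x,x)$ is smooth. Together with Lemmas \ref{lem:green} and \ref{lem:diff}, this shows that $1/\rho-\Gamma$ is continuous for every fundamental solution $\Gamma$.

The function $\rho^2$ is smooth near the diagonal and vanishes on it to second order. Hence, in local coordinates and on compact sets, $k=G_b$ satisfies
\begin{equation}\label{kernel}
\big|\partial_{x,y}^\alpha(\partial_x+\partial_y)^\beta k(x,y)\big|\le C_{\alpha,\beta}\,|x-y|^{-1-|\alpha|}.
\end{equation}
This class of kernels is preserved by $\partial_{x_i}+\partial_{y_i}$.

If $|w|^{1/2}R_b|w|^{1/2}$ has norm less than one, iteration of \eqref{res} gives
\begin{equation}\label{series}
\phi_{b+w}-\phi_b=\sum_{n\ge1}(-1)^{n-1}T_n,\qquad
T_n(x):=\frac1{4\pi}\int_DG_b(x,\cdot)\,w\,(R_bw)^{n-1}G_b(x,\cdot).
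\end{equation}
When $w$ is compactly supported in a chart, $T_n$ has the form
\begin{equation}\label{chain}
T(x)=\int k_0(x,y_1)f_1(y_1)\,k_1(y_1,y_2)\cdots f_n(y_n)\,k_n(y_n,x)\,dy_1\cdots dy_n ,
\end{equation}
where $k_i=G_b$ and $f_i$ is $w/(4\pi)$ times the volume density. The substitution $y_i=x+h_i$ yields the following rule. The derivative $\partial_jT$ is a sum of $2n+1$ integrals of the same form, in each of which either one $f_i$ is replaced by $\partial_jf_i$ or one $k_i$ is replaced by $(\partial_{x_j}+\partial_{y_j})k_i$. A similar telescoping formula holds for $T(\cdot+h)-T$.

\section{Smoothness of the potential}\label{app:reg}

\begin{proposition}\label{prop:reg}
Let $\Gamma$ be a fundamental solution for $a\in L^\infty_{\rm loc}(\Omega)$, with Robin function $\phi$. Then $\phi$ is smooth if and only if $a$ is smooth.
\end{proposition}

\begin{proof}
If $a$ is smooth, so is $\phi$, by \eqref{had} and \eqref{six}. Conversely, let $\phi$ be smooth. For an integer $m\ge0$ and $\theta\in\{0,\frac23\}$ we set $Y^{m,0}=W^{m,\infty}$ and $Y^{m,2/3}=C^{m+2/3}$. We shall prove that
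\begin{equation}\label{boot}
a\in Y^{m,\theta}_{\rm loc}\qquad\Longrightarrow\qquad a\in C^{m+\theta+2/3}_{\rm loc}.
\end{equation}
Starting from $Y^{0,0}=L^\infty$ and using $C^{m+4/3}\subset Y^{m+1,0}$, this gives smoothness by induction.

Fix a point $x_*$ and a small coordinate ball $D$ around it. Let $w=\zeta a$, where $0\le\zeta\le1$ is smooth, equal to $1$ near $x_*$ and supported in a ball of radius $\eps$. We take $\eps$ so small that $\eps^2\|w\|_\infty$ is small. By \eqref{series} with $b=0$, near $x_*$ we have
\begin{equation}\label{decomp}
\phi=\phi_0^D+T_1+\sum_{n\ge2}(-1)^{n-1}T_n+(G_w^D-\Gamma)(x,x).
\end{equation}
Put $\kappa:=m+1+\theta+\frac23$. The first term on the right is smooth. The last one is of class $C^\kappa$ near $x_*$, by $W^{2,p}$ or Schauder estimates for \eqref{six}.

\emph{Step 1.} We estimate an integral \eqref{chain} with $n\ge2$, where the kernels satisfy \eqref{kernel} and the $f_i$ are bounded and supported in a ball of radius $2\eps$. For $y,y'$ in this ball,
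$$
\int\frac{dz}{|y-z|\,|z-y'|}\le\frac{C\eps^2}{|y-y'|},
$$
the integral being taken over the same ball. Integrating out $y_2,\dots,y_{n-1}$, we can therefore write $T(x)=P(x,x)$ with
$$
P(x,x')=\iint k_0(x,y)\,Q(y,y')\,k_n(y',x')\,dy\,dy',\qquad|Q(y,y')|\le\frac N{|y-y'|}.
$$
Here $N$ is the product of the norms $\|f_i\|_\infty$, of the constants $C_{0,0}$ in \eqref{kernel} for $k_1,\dots,k_{n-1}$, and of $(C\eps^2)^{n-2}$.

The function $V(y,x')=\int Q(y,y')k_n(y',x')\,dy'$ is bounded by $CN$. It is H\"older continuous of order $\frac23$ in $x'$ with constant $CN$, uniformly in $y$, because
$$
|k_n(y',x')-k_n(y',x'')|\le C|x'-x''|^{2/3}\big(|y'-x'|^{-5/3}+|y'-x''|^{-5/3}\big)
$$
and $1+\frac53<3$. Moreover, $x\mapsto\nabla_xk_0(x,\cdot)$ is H\"older continuous of order $\frac23$ with values in $L^1$. Thus $\nabla_xP=\int\nabla_xk_0(x,y)V(y,x')\,dy$ is of class $C^{2/3}$ in $(x,x')$. The same argument applies to $\nabla_{x'}P$, and we obtain $\|T\|_{C^{5/3}}\le CN$.

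\emph{Step 2.} We apply Step 1 to the terms produced by the rule following \eqref{chain}. In a derivative of $T_n$ of order at most $m$, or in a difference of such a derivative, at most $m+1$ factors are altered. By the choice of $\eps$, each of the remaining pairs $f_i,k_i$ contributes a factor at most $\frac12$ to $N$. Hence, for $n\ge2$, $|\beta|\le m$ and small $h$,
$$
\|\partial^\beta T_n\|_{C^{5/3}}\le Cn^m2^{-n},\qquad
\|\partial^\beta T_n(\cdot+h)-\partial^\beta T_n\|_{C^{5/3}}\le Cn^{m+1}2^{-n}|h|^\theta .
$$
If $\theta=0$, the first bound shows that the sum in \eqref{decomp} is of class $C^\kappa$. If $\theta=\frac23$, the second bound shows that its derivatives of order $m+1$ have second differences of size $\mathcal O(|h|^{4/3})$. By Zygmund's characterization of H\"older spaces, the sum is again of class $C^\kappa$.

\emph{Step 3.} It now follows from \eqref{decomp} that $T_1=\frac1{4\pi}\int G_0^D(\cdot,z)^2w(z)\,dz$ is of class $C^\kappa$ near $x_*$. By \eqref{had}, near the diagonal the kernel of this operator is
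$$
\frac1{4\pi}\Big(\frac{A^2}{\rho^2}+\frac{2AB}\rho+B^2\Big).
$$
So it is a classical pseudodifferential operator of order $-1$ with principal symbol $\pi/(2|\xi|_g)$, and in particular it is elliptic. Local elliptic regularity in H\"older spaces \cite[Chapter 13, Section 8]{Ta} gives $w\in C^{\kappa-1}$ near $x_*$. This proves \eqref{boot}.
\end{proof}

\end{document}
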